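# The return times theorem along polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a bounded function on a measure-preserving system $(X,\mu,T)$. We prove that for almost every $x$ the averages $\frac1N\sum_{n\le N}f(T^{P(n)}x)g(S^{Q(n)}y)$ converge for almost every $y$, simultaneously for all systems $(Y,\nu,S)$, all bounded $g$ and all integer polynomials $P,Q$. We also prove the Wiener–Wintner theorem along every polynomial orbit, with uniformity in the frequency. This answers questions of Assani–Presser and Eisner–Krause.

## 1. Introduction

A *system* is a probability space with an invertible measure-preserving transformation. We write $e(t)=e^{2\pi it}$.

**Theorem 1 (polynomial return times).** Let $(X,\mu,T)$ be a system and let $f\in L^p(X)$, $1<p\le\infty$. There is a set $X_f$ of full measure with the following property. For every $x\in X_f$, all $P,Q\in\mathbb Z[n]$, every system $(Y,\nu,S)$ and every $g\in L^q(Y)$ with $1/p+1/q<1$, the averages
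$$\frac1N\sum_{n\le N}f(T^{P(n)}x)\,g(S^{Q(n)}y)\tag{1.1}$$
converge for $\nu$-almost every $y$.

**Theorem 2 (Wiener–Wintner along polynomials).** Let $f\in L^p(X)$, $p>1$, and let $P,Q\in\mathbb Z[n]$ be nonconstant. For almost every $x$, the averages
$$\frac1N\sum_{n\le N}f(T^{P(n)}x)\,e(\theta Q(n))\tag{1.2}$$
converge for every $\theta\in\mathbb R$. Suppose also that $T$ is ergodic and that one of the following holds:

1. $f$ is orthogonal to all eigenfunctions;
2. $1,P,Q$ are linearly independent, and $f$ is orthogonal to all eigenfunctions whose eigenvalues are roots of unity.

Then, for almost every $x$, (1.2) tends to zero uniformly in $\theta$, and the limits in Theorem 1 are zero.

Both theorems fail for $p=1$, already for $P(n)=n^2$ with $g=1$ or $\theta=0$ [BM].

### Previous results

For $P(n)=Q(n)=n$, Theorem 1 is Bourgain's return times theorem; see [B2, Appendix], and [DLTT] for a larger range of exponents. For a *fixed* $(Y,\nu,S,g)$, convergence of (1.1) for almost every $(x,y)$ follows from Bourgain's polynomial ergodic theorem for commuting transformations [B1, Theorem 6], [MT]. The content of Theorem 1 is that a single null set works for all second systems. The multilinear theorem of [KMPWW] does not provide such a null set either.

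For $P(n)=n$, convergence of (1.2) is due to Wiener–Wintner and Lesigne [Les]; see [BJT] for quantitative forms. For $P(n)=n^2$ and $Q(n)=n$, Eisner and Krause [EK] proved uniform convergence when $\theta$ ranges over a set of $c$-badly approximable numbers of upper Minkowski dimension less than $1/16$. They left open the case of all $\theta$. They also raised the case $Q(n)=n$ of Theorem 1, referring to Assani and Presser [AP, Question 7.1].

The Wiener–Wintner theorem along the primes was proved recently in [F+]. Fornal and Krause [FK] treat double recurrence, and discuss return times, for arithmetic weights whose Fourier coefficients at $a/q$ are $O(q^{-1+o(1)})$. They explain why the squares lie outside that method.

To my knowledge, Theorem 1 is new whenever $P,Q$ are nonconstant and not both linear, and Theorem 2 is new whenever $\deg P\ge2$. The modulation-invariant case $P=Q=n^2$ is included.

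### Outline

Section 3 proves an inverse theorem at one scale, with quasi-polynomial bounds. It uses dual functions as in [PP] and step reduction as in [L, KKL2].

Section 4 approximates $f$ at all locations and scales by trigonometric polynomials. Choosing them by convex minimization makes their increments square-summable. Section 5 reduces all large scales to one small scale, with losses that are only polylogarithmic in the number of frequencies. The quasi-polynomial gain beats these losses (Section 6).

Sections 7 and 8 turn this into a maximal multiplier estimate, in the spirit of [DLTT, OSTTW]. Section 9 deduces the theorems.

## 2. Conventions and quoted results

If $P$ or $Q$ is constant, Theorem 1 is Bourgain's polynomial ergodic theorem [B2]. Otherwise we absorb the constant terms into $f$ and $g$, so that $P(0)=Q(0)=0$. Put $d=\deg P$ and $d'=\deg Q$, and let $p_0$ be the leading coefficient of $P$.

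We may replace $Q$ by $|p_0|Q$. This does not change suprema over $\theta$, and the tower of height $|p_0|$ over $Y$ carries a transformation whose $|p_0|$-th power is $S\times\mathrm{id}$. Thus
$$Q=\kappa P+D,\qquad \kappa\in\mathbb Z,\quad D\in\mathbb Z[n],$$
where either $\kappa=0$ and $\deg D\ne d$, or $\kappa\neq0$ and $\deg D<d$. In the second case $D$ may vanish. If $D\ne0$, let $\ell\ge1$ be its degree and $p_1$ its leading coefficient. If $D=0$, put $\ell=1$ and $p_1=0$.

Let $\mathbb T=\mathbb R/\mathbb Z$, and write $n\sim N$ for $N<n\le 2N$. For $h:\mathbb Z\to\mathbb C$ put
$$A_Nh(x,\theta)=\mathbb E_{n\sim N}\,h(x+P(n))e(\theta Q(n)),\qquad \sigma_N(\xi,\theta)=\mathbb E_{n\sim N}\,e(\xi P(n)+\theta Q(n)).$$
Let $L_N$ be $(2N)^d$ times the sum of the absolute values of the coefficients of $P$.

For an interval $J$ of integers, $L^p(J)$ uses normalized counting measure and $\ell^p(J)$ uses counting measure. The characters with frequencies in $\widehat J=|J|^{-1}\mathbb Z/\mathbb Z$ form an orthonormal basis of $L^2(J)$. For $\Xi\subset\widehat J$, let $\Pi_\Xi$ be the corresponding projection. Define
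$$\|h\|_{\mathcal F(J)}=\sup_{\xi\in\mathbb T}\ \sup_{J'\subset J\text{ an interval}}\ \frac1{|J|}\Big|\sum_{m\in J'}h(m)e(\xi m)\Big|.$$
For a sequence $(y_N)$ put
$$\|y\|_V=\sup_N|y_N|+\sup_{N_0<N_1<\cdots}\Big(\sum_i|y_{N_{i+1}}-y_{N_i}|^2\Big)^{1/2}.$$
For multipliers $m_N$ on $\mathbb T$, let $\|(m_N)\|_*$ be the norm of $g\mapsto\sup_N|(m_N\widehat g)^\vee|$ on $\ell^2(\mathbb Z)$. Constants $c,C$ and implied constants may depend on $P$, $Q$ and a lacunarity parameter $\rho>1$.

A real polynomial $\sum\varphi_jn^j$ is *$R$-major at scale $N$* if there is a positive integer $q\le R$ with $\|q\varphi_j\|_{\mathbb T}\le RN^{-j}$ for all $j\ge1$. Shifting the variable by an integer of size $O(N)$ changes $R$ by a bounded factor.

We use the following results. In them, all degrees are bounded.

**(W) Weyl's inequality** [GT, Proposition 4.3]. If $|\mathbb E_{n\sim N}e(\varphi(n))|\ge\epsilon$, then $\varphi$ is $(2/\epsilon)^C$-major at scale $N$.

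**(B) Bourgain's lemma** [B2, §4, Lemmas 4.4 and 4.11]. For finite nonempty $\Theta\subset\mathbb T$,
$$\big\|(1_{\{\operatorname{dist}(\cdot,\Theta)\le2^{-j}\}})_{j\ge0}\big\|_*\lesssim\log^2(2|\Theta|).$$

**(K) Box norm control** [KKL1, Theorem 1.6]. The box norm of $h$ along sets $H_1,\dots,H_s$ is the $2^s$-th root of
$$\mathbb E_x\,\mathbb E_{y_i^0,y_i^1\in H_i}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}h\Big(x+\sum_iy_i^{\omega_i}\Big),$$
where $\mathcal C$ is complex conjugation. Let $\mathbf P_0=0,\mathbf P_1,\dots,\mathbf P_m$ be fixed polynomials of degree at most $d$ with coefficients in $\mathbb Z^r$, whose degree-$d$ coefficients $\mathbf c_j$ are distinct. Let $h_j$ be 1-bounded and supported on $[X]^r$, and let $C\delta^{-C}\le N\le cX^{1/d}$. If
$$\Big|\sum_{\mathbf x}\mathbb E_{n\le N}\prod_jh_j(\mathbf x+\mathbf P_j(n))\Big|\ge\delta X^r,$$
then $h_0$ has box norm $\gtrsim\delta^C$ along the progressions $\mathbf c_j\cdot[-N^d,N^d]$, $1\le j\le m$, each repeated boundedly many times. Here $\mathbb E_{\mathbf x}$ means $X^{-r}\sum_{\mathbf x}$.

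**(I) The inverse theorem** [LSS]. A 1-bounded function with $U^s[L]$ norm at least $\delta$, where $\delta<1/10$, correlates with a nilsequence $\Psi(g(n)\Gamma)$ of degree $s-1$ and dimension $\log^{O(1)}(1/\delta)$. The complexity, the Lipschitz norm and the reciprocal of the correlation are at most $\exp(\log^{O(1)}(1/\delta))$.

**(L) Leng's equidistribution theorem** [L, main theorem and Lemma A.1]. Let $R>10$, and let $G/\Gamma$ be a filtered $s$-step nilmanifold of dimension $m$ and complexity at most $R$. Let $\Psi$ be $R$-Lipschitz, with a nonzero vertical frequency $\chi$ of size at most $R$ on the last nontrivial term $G_{(s)}$ of the lower central series. Suppose $|\mathbb E_{n\le N}\Psi(g(n)\Gamma)|\ge1/R$.

Then, with $R'=R^{O(m^{O(1)})}$, either $N\le R'$ or there are at most $m$ horizontal characters $\eta_i$ of size at most $R'$ such that:

- each $\eta_i\circ g$ is $R'$-major at scale $N$;
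- $\chi([w_1,\dots,w_s])=0$ whenever $w_1,\dots,w_s\in G'=\bigcap_i\ker\eta_i$.

Moreover, any such characters with the first property give a factorization $g=\varepsilon g'\gamma$. Here $g'$ is a polynomial sequence in $G'$, $\varepsilon$ is smooth at scale $N$, and $\gamma$ is rational, with bounds of the same form.

We also use the standard operations on nilsequences with the bounds in the appendices of [L]: vertical Fourier expansion, passage to rational subgroups and quotients, and periodicity of rational sequences.

## 3. One scale

**Proposition 3.** There is a function $K(\delta)=\exp(C\log^C(1/\delta))$, $0<\delta<1/10$, with the following property. Let $J$ be an interval with $|J|\le100L_N$, let $E$ be a set with $E+[-L_N,L_N]\subset J$, and let $\theta:E\to\mathbb T$ be arbitrary. Define $U:\ell^2(J)\to\ell^2(E)$ by $Uh(x)=A_Nh(x,\theta(x))$. Then there is $\Xi\subset\widehat J$ with
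$$|\Xi|\le K(\delta),\qquad \|U(1-\Pi_\Xi)\|\le\delta.$$

Since
$$U\Pi_\Xi h(x)=\sum_{\xi\in\Xi}\sigma_N(\xi,\theta(x))\ \mathbb E_{m\in J-x}\,h(x+m)e(-\xi m),\tag{3.1}$$
the proposition gives
$$|U\Pi_\Xi h(x)|\le K(\delta)\|h\|_{\mathcal F(J)},\qquad \|U\|\le\delta+K(\delta)\sup_{x\in E,\ \xi}|\sigma_N(\xi,\theta(x))|.\tag{3.2}$$

**Proof.** Assume $E\neq\emptyset$ and translate so that $J=[L]$, where $L\approx N^d$. Call a quantity *controlled* if it is at most $\exp(\log^{O(1)}(1/\delta))$, and *substantial* if its reciprocal is controlled. "Major" means $R$-major with $R$ controlled. A *controlled nilsequence* is one with bounds as in (I). If $N$ is controlled we take $\Xi=\widehat J$, so we may assume that $N$ exceeds every controlled quantity below.

*Claim.* If $E'\subset E$ and $\|1_{E'}U\|>\delta$, then $\theta$ maps a subset of $E'$ of substantial density in $J$ into an arc of length $\delta N^{-d'}$.

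Call a 1-bounded function $\psi$ *detected* if $\mathbb E_{x\in J}1_{E'}(x)|U\psi(x)|$ is substantial. The operator $U$ is an $\ell^1$ contraction. So if a detected function is approximated closely enough in $L^1(J)$ by a combination of 1-bounded functions with controlled coefficient sum, then one of those functions is detected.

The indicator of a progression with controlled difference can be approximated in this way by linear phases. This gives the following principle.

($\dagger$) Suppose $\psi$ is detected, and $J$ is split into a controlled number of such progressions, on each of which $\psi$ is close enough to a 1-bounded function $\psi'$. Then $e(\xi\,\cdot)\psi'$ is detected for some $\xi$ and one of the $\psi'$.

*Step 1: a controlled nilsequence is detected.* By (W), the set $\{\xi:|\sigma_N(\xi,0)|>\epsilon\}$ has measure $O(\epsilon^{-C}N^{-d})$. Thus $\int|\sigma_N(\xi,0)|^b\,d\xi\lesssim N^{-d}$ for some fixed $b>2$. Plancherel, Hölder and Hausdorff–Young, applied to $|h|$, give
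$$\|U^*h\|_{L^2(J)}\lesssim\|h\|_{L^r(J)},\qquad 1/r=1/2+1/b.$$

Take $h$ supported on $E'$ with $\|h\|_{L^2(J)}=1$ and $\|U^*h\|_{L^2(J)}>\delta$. By the last inequality we may discard the values of $h$ exceeding $\delta^{-C}$. After rescaling, $|h|\le1$, and $F=U^*h$ is 1-bounded with
$$\langle UF,h\rangle=\|F\|_{L^2(J)}^2\ge\delta^{O(1)}.$$

Extend $F$ by zero. For $\delta^{O(1)}L$ values of $x$, the function $n\mapsto F(x+P(n))1_{n\sim N}$ has correlation $\delta^{O(1)}$ with a polynomial phase of degree $d'$. Its Gowers norm of order $t=d'+1$ is therefore at least $\delta^{O(1)}$. By positivity of these norms,
$$\sum_{x,n\in\mathbb Z}\ \sum_{\mathbf y\in\mathbb Z^t}\ \prod_{\omega\in\{0,1\}^t}\mathcal C^{|\omega|}F\big(x+P(n+\omega\cdot\mathbf y)\big)1_{n+\omega\cdot\mathbf y\sim N}\ \ge\ \delta^{O(1)}N^{d+t+1}.$$

Replace $y_i$ by $y_i+2^{i-1}m$, average over $m\in[N]$, and fix $(n,\mathbf y)$ by pigeonholing among the $O(N^{t+1})$ contributing values. The indicators restrict $m$ to an interval, which we shift to $[N']$. We obtain $\delta^{O(1)}N\le N'\le N$ and
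$$\Big|\sum_x\mathbb E_{m\le N'}\prod_{j=0}^{2^t-1}F_j\big(x+P(b_j+jm)-P(b_j)\big)\Big|\ge\delta^{O(1)}N^d.$$
Here $b_j=O(N)$, and $F_j$ is a translate of $F$ or $\overline F$ by $O(N^d)$. We view this in $\mathbb Z/L'\mathbb Z$, where $L'$ is a large constant multiple of $L$.

The lower coefficients of these polynomials are unbounded, so we lift before applying (K). For $j\ge1$ set
$$\mathbf P_j(m)=p_0j^dm^d\,\mathbf e_0+\sum_{1\le i<d}m^i\,\mathbf e_{j,i},$$
where the $\mathbf e$'s form a basis of a lattice. Let $\pi$ be the homomorphism to $\mathbb Z/L'\mathbb Z$ sending $\mathbf e_0$ to $1$ and $\mathbf e_{j,i}$ to the coefficient of $m^i$ in $P(b_j+jm)$. Apply (K) to the functions $F_j\circ\pi$, restricted to cubes whose side tends to infinity.

It follows that $F$ has box norm at least $\delta^{O(1)}$ along sets $H_1,\dots,H_s\subset\mathbb Z/L'\mathbb Z$, each of density at least $\delta^{O(1)}$, where $2\le s\lesssim1$. In the definition of the box norm, fix $x$ and all the $y_i^0$. Apart from $F(x+\sum y_i^1)$, every factor omits one of the remaining variables, and so does each $1_{H_i}(y_i^1)$. The Cauchy–Schwarz inequality therefore gives $\|F\|_{U^s(\mathbb Z/L'\mathbb Z)}\ge\delta^{O(1)}$.

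By (I), $F$ has substantial correlation with a 1-bounded controlled nilsequence $\psi$. Since $\langle F,\psi\rangle=\langle h,U\psi\rangle$, this $\psi$ is detected.

*Step 2: the step can be reduced to one.* We first note that if $\varphi$ is a real polynomial, $x\in J$, and $\varphi(x+P(n))$ is major at scale $N$, then $\varphi$ is major at scale $L$. Indeed, let $\varphi_jm^j$ be the leading term of $\varphi(x+m)$. The coefficient of $n^{jd}$ shows that $\varphi_jm^j$ is major at scale $L$. Then $\varphi_jP(n)^j$ is major at scale $N$, so we can subtract it and induct.

Let $\psi(m)=\Psi(g(m)\Gamma)$ be detected and controlled, with $G$ of step $s\ge2$. By vertical Fourier expansion we may assume that $\Psi$ has a vertical frequency $\chi$ of controlled size. If $\chi=0$, we pass to $G/G_{(s)}$.

Otherwise, choose $x$ with $|U\psi(x)|$ substantial. Apply (L) on $G\times\mathbb R$ to the function $\Psi\otimes e(\cdot)$ and the sequence
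$$n\mapsto\big(g(x+P(N+n)),\ \theta(x)Q(N+n)\big).$$
Here $G$ carries the filtration $(G_{\lceil i/d\rceil})_i$, and $\mathbb R$ carries the filtration of degree $d'$. We obtain horizontal characters $(w,t)\mapsto\eta_i(w)+k_it$.

If all $k_i$ vanish, put $\eta_i'=\eta_i$. Otherwise assume $k_1\ne0$ and put $\eta_i'=k_1\eta_i-k_i\eta_1$. In both cases $\eta_i'(g(x+P(n)))$ is major at scale $N$, so $\eta_i'\circ g$ is major at scale $L$.

Every $w$ in $G'=\bigcap\ker\eta_i'$ lifts to the joint kernel in $G\times\mathbb R$: take $t=0$ in the first case and $t=-\eta_1(w)/k_1$ in the second. As $s\ge2$, it follows that $\chi$ vanishes on $G'_{(s)}$.

Factor $g=\varepsilon g'\gamma$ at scale $L$, with $g'$ in $G'$. Split $J$ into a controlled number of progressions on which $\gamma\Gamma$ is constant and $\varepsilon$ is nearly constant. On each of them $\psi$ is close to
$$\Psi\big(\varepsilon_0\gamma_0\cdot\gamma_0^{-1}g'(m)\gamma_0\,\Gamma\big)$$
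for some $\varepsilon_0,\gamma_0$ of controlled size. Since $G'$ is normal, this is a controlled nilsequence on $G'/(G'\cap\Gamma)$. It is invariant under $G'_{(s)}$, so it has step at most $s-1$. By ($\dagger$), a controlled nilsequence of step at most $s-1$ is detected.

*Step 3: the abelian case.* After boundedly many iterations and a Fourier expansion, some $e(\varphi)$ is detected, where $\varphi$ is a real polynomial of bounded degree $j$. By (W), the polynomial
$$\varphi(x+P(n))+\theta(x)Q(n)$$
is major at scale $N$ for a set of $x\in E'$ of substantial density.

If $j\ge2$ and $jd>d'$, the coefficient of $n^{jd}$ shows that the leading term of $\varphi$ is major at scale $L$. Its exponential is then nearly constant on suitable progressions, and ($\dagger$) lowers $j$.

We may therefore assume that $j\le1$ or $jd\le d'$. The coefficient of $n^{d'}$ in $\varphi(x+P(n))$ is now independent of $x$. Hence these values $\theta(x)$ lie in a controlled number of arcs of length $\delta N^{-d'}$. This proves the Claim.

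*Conclusion.* Applying the Claim repeatedly gives a partition $E=E_0\cup E_1\cup\dots\cup E_m$, with $m$ controlled, such that $\|1_{E_0}U\|\le\delta$ and $|\theta(x)-\theta_i|\le\delta N^{-d'}$ on $E_i$ for $i\ge1$. Let $\Xi$ consist of those $\xi\in\widehat J$ with $|\sigma_N(\xi,\theta_i)|>\delta/m$ for some $i$. By (W), applied to the coefficient of $n^d$, its size is controlled.

Let $\Pi_\Xi h=0$. On $E_i$ we have
$$|Uh(x)-A_Nh(x,\theta_i)|\lesssim\delta\,\mathbb E_{n\sim N}|h(x+P(n))|.$$
Parseval's identity gives $\|A_Nh(\cdot,\theta_i)\|_{\ell^2(E_i)}\le(\delta/m)\|h\|_{\ell^2(J)}$. Thus $\|U(1-\Pi_\Xi)\|\lesssim\delta$, and we rescale $\delta$. ∎

## 4. Approximation at all locations and scales

In Sections 4–7 we fix $f:\mathbb Z\to\mathbb C$ with $|f|\le1$ and a finite set of *scales* $\mathcal S\subset\{\lfloor\rho^j\rfloor:j\ge0\}$. All bounds are uniform in $f$ and $\mathcal S$.

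Consider the two nested grids, indexed by $t\in\{0,1\}$, with intervals
$$[j4^i,(j+1)4^i)+t(4^i-1)/3\qquad(i\ge0,\ j\in\mathbb Z).$$
Given a grid, let $I(x,N)$ be its interval of length $4^i$ containing $x$, where $i$ is least with $4^{i-1}\ge2L_N$. Call $N$ *admissible for $x$* if $x+[-L_N,L_N]\subset I(x,N)$. The endpoints of the two grids at this length are at least $4^{i-1}$ apart. Hence every $N$ is admissible for $x$ in at least one grid.

Fix one grid and an interval $I_0$ of it that is longer than all $I(x,N)$, $N\in\mathcal S$. Points $x$ lie in $I_0$, and densities are relative to $I_0$. Let $k$ be a large integer and put $\lambda=2^{-k}$.

A *piece* is a grid interval $J_\alpha\subset I_0$ together with a $|J_\alpha|$-periodic function
$$v_\alpha=\sum_{\xi\in\Lambda_\alpha}c_{\alpha,\xi}\,e(\xi\,\cdot),\qquad\Lambda_\alpha\subset\widehat{J_\alpha}.$$

**Lemma 4.** There is a finite family of pieces with
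$$|\Lambda_\alpha|\lesssim\lambda^{-36},\qquad|c_{\alpha,\xi}|\lesssim\lambda^{-1},\qquad\sum_\alpha\|v_\alpha\|_{\ell^2(J_\alpha)}^2\lesssim k|I_0|\tag{4.1}$$
and the following properties. For $x$ outside a set of density $O(\lambda)$ and every $N\in\mathcal S$, there is a set $\mathcal A(x,N)$ of pieces with $J_\alpha\supset I(x,N)$. Writing $w^k_{x,N}=\sum_{\alpha\in\mathcal A(x,N)}v_\alpha$, we have:

1. $\|f-w^k_{x,N}\|_{\mathcal F(I(x,N))}\le3\lambda$.
2. The pieces fall into $O(k)$ classes, and $\mathcal A(x,N)$ contains at most one piece from each. For fixed $x$ and $\alpha$, the scales with $\alpha\in\mathcal A(x,N)$ are consecutive in $\mathcal S$.
3. If $\|f\|_{\mathcal F(J)}\le\lambda$ for all grid intervals $J\supset I(x,N)$, then $w^k_{x,N}=0$.

**Proof.** Let $\|u\|_{\mathcal W(I)}$ be the infimum of $\sum|a_i|$ over representations $u=\sum a_i1_{J_i}e(\xi_i\,\cdot)$ on $I$, with the $J_i$ intervals. This norm is dual to $\mathcal F(I)$ and does not increase under restriction to subintervals.

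Let $u_I$ minimize
$$\mathcal E_I(u)=\|f-u\|_{L^2(I)}^2+2\lambda\|u\|_{\mathcal W(I)}.$$
Comparison with $u=0$ gives $\mathcal E_I(u_I)\le1$ and $\|u_I\|_{\mathcal W(I)}\le1/(2\lambda)$. Perturbing by small multiples of $1_Je(\xi\,\cdot)$ gives $\|f-u_I\|_{\mathcal F(I)}\le\lambda$. Expanding the square shows that $u_I=0$ if $\|f\|_{\mathcal F(I)}\le\lambda$.

Strong convexity gives $\mathcal E_I(u)\ge\mathcal E_I(u_I)+\|u-u_I\|^2_{L^2(I)}$. Hence, for any partition of $I$ into intervals $I'$,
$$\sum_{I'}\|u_I-u_{I'}\|^2_{\ell^2(I')}\le|I|\,\mathcal E_I(u_I)-\sum_{I'}|I'|\,\mathcal E_{I'}(u_{I'}).\tag{4.2}$$

Let $\mathcal P_0=\{I_0\}$. To obtain $\mathcal P_{j+1}$, split each $J\in\mathcal P_j$ into the maximal grid intervals $J'\subset J$ with $\|u_J-u_{J'}\|_{L^2(J')}>\lambda$, together with the remaining singletons. Put $F_j=\sum_{J\in\mathcal P_j}u_J1_J$. By (4.2), there are numbers $1\ge\epsilon_0\ge\epsilon_1\ge\dots\ge0$ with
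$$\|F_i-F_j\|^2_{L^2(I_0)}\le\epsilon_i-\epsilon_j\qquad(i<j).\tag{4.3}$$

The union of the non-singleton intervals of $\mathcal P_j$ decreases with $j$ and has density at most $\lambda^{-2}(\epsilon_{j-1}-\epsilon_j)$. For $j=H:=\lambda^{-3}$ its density is therefore at most $\lambda$. Discard this set.

For a remaining $x$ and $I=I(x,N)$, let $j<H$ be the last index for which $I$ lies in an interval of $\mathcal P_j$. Then $\|F_j-u_I\|_{L^2(I)}\le\lambda$, so $\|f-F_j\|_{\mathcal F(I)}\le2\lambda$. Also $j$ is monotone in $N$.

Take as preliminary pieces $(I_0,F_0)$ and all pairs $(J,F_b-F_a)$, where $[a,b)$ is a dyadic subinterval of $[0,H)$ and $J\in\mathcal P_b$. Classify them by $b-a$, with $(I_0,F_0)$ in a class of its own. The energy bound in (4.1) follows from (4.3).

The binary expansion of $j$ splits $[0,j)$ into dyadic intervals of distinct lengths. This expresses $F_j$ on $I$ as a sum of preliminary pieces and defines $\mathcal A(x,N)$. A given $[a,b)$ is used either for $b\le j<2b-a$ or never. Thus (2) holds. Under the hypothesis of (3), all the pieces used are zero.

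Each preliminary piece has $\mathcal W(J)$ norm at most $1/\lambda$. The Fourier coefficients of $1_{J'}e(\xi\,\cdot)$ on $\widehat J$ have $\ell^{3/2}$ norm $O(1)$. Keeping the $\lambda^{-36}$ largest coefficients of a preliminary piece therefore produces $v_\alpha$ with $L^2(J)$ error $O(\lambda^5)$.

Since $\sum|J_\alpha|\le2H|I_0|$, the sum of the absolute errors has $L^1(I_0)$ norm $O(\lambda^2)$. Discard all grid intervals on which its mean exceeds $\lambda$. Their union has density $O(\lambda)$, and (1) follows. ∎

## 5. Reducing all large scales to one scale

In this section we take any family of pieces satisfying (4.1). Put
$$B=\lambda^{-C_0},\qquad N_*=2^{k^3},\qquad N_1=N_*^2,$$
where $C_0$ is a large constant. Write $A_*=A_{N_*}$ and $\sigma_*=\sigma_{N_*}$. Let $\mathcal R(B)\subset\mathbb T$ be the set of rationals with denominator at most $B$. For large $k$, every quantity $B^{O(k)}$ below is less than $N_*^{1/10}$. This makes the rational approximations below unique.

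### Resonance

Call $(\xi,\theta)$ *resonant at $N$* if
$$\xi+\kappa\theta=r+\beta,\quad\theta=r'+\beta',\qquad r,r'\in\mathcal R(B),\quad|\beta|\le BN^{-d},\quad|\beta'|\le BN^{-\ell}.$$
If $D=0$, omit the equation for $\theta$ and put $r'=\beta'=0$. Resonance at $N$ implies resonance at all smaller scales.

We have $\xi P+\theta Q=(\xi+\kappa\theta)P+\theta D$, and $P,D$ have different degrees. Applying (W) to the two leading coefficients in turn gives
$$|\sigma_N(\xi,\theta)|\lesssim B^{-c}\quad\text{unless $(\xi,\theta)$ is resonant at $N$},\tag{5.1}$$
where $0<c\le1$. This holds for any value of the parameter $B$. We choose $C_0$ so that $B^{-c}\le\lambda^{40}$. An error $O(B^{-c})$ in each frequency of a piece then sums to $O(\lambda^3)$.

Define
$$\Phi(s,s')=\int_1^2e(p_0st^d+p_1s't^\ell)\,dt=\int\phi_{s'}(y)e(sy)\,dy,$$
by substituting $y=p_0t^d$. The function $\phi_{s'}$ is bounded, is supported in $|y|\le2^d|p_0|$, and has total variation $O(1+|s'|)$.

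Suppose $(\xi,\theta)$ is resonant at $N\ge N_1$, and let $\mathfrak g$ be the mean of the periodic function $e(rP(n)+r'D(n))$. Splitting into residue classes gives
$$\sigma_N(\xi,\theta)=\mathfrak g\,\Phi(\beta N^d,\beta'N^\ell)+O(B^3/N),\qquad\sigma_*(\xi,\theta)=\mathfrak g+O(B^2/N_*).$$
Hence
$$\sigma_N(\xi,\theta)=\sigma_*(\xi,\theta)\,\Phi(\beta N^d,\beta'N^\ell)+O(1/B).\tag{5.2}$$

### Cells and blocks

The next lemma uses the random-ordering idea of [CKR].

**Lemma 5.** A graph with at most $M$ vertices, $M\ge2$, has a family of vertex sets, called *cells*, such that:

- each cell lies in a ball of radius $O(\log M)$;
- each vertex lies in $O(\log^2M)$ cells;
- each ball of radius one lies in a cell.

**Proof.** Given an ordering of the vertices and a radius $r$, assign every vertex to the first vertex within distance $r$ of it. This partitions the graph.

For each vertex $\xi$ there is $1\le r\le2\log_2M+1$ such that the ball of radius $r+1$ about $\xi$ has at most twice the size of the ball of radius $r-1$. For a random ordering, with probability at least $1/2$, the first vertex of the larger ball lies in the smaller one. In that case the whole unit ball about $\xi$ is assigned to this vertex.

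Take all these radii and $\lfloor\log_2M\rfloor+1$ independent orderings, and apply the union bound. ∎

Apply the lemma to each $\Lambda_\alpha$, joining $\xi$ and $\xi'$ when $\xi-\xi'$ is within $2BN_1^{-d}$ of $\mathcal R(B^2)$. Adding along paths, we can write every element of a cell with center $\xi_0$ as
$$\xi=\xi_0+r(\xi)+b(\xi),\qquad r(\xi)\in\mathcal R(B^{O(k)}),\quad|b(\xi)|\lesssim kBN_1^{-d}.$$

List each cell in increasing order of $b(\xi)$. A *block* $\omega$ is a subset whose positions in this list form a dyadic interval. Any run of consecutive elements is a disjoint union of $O(k)$ blocks. Let $v_\omega$ be the part of $v_\alpha$ with frequencies in $\omega$. Each frequency lies in $O(k^3)$ blocks, so Parseval's identity gives
$$\sum_\alpha\sum_{\omega\text{ of }\alpha}\|v_\omega\|^2_{\ell^2(J_\alpha)}\lesssim k^4|I_0|.\tag{5.3}$$

Let $\mathcal B(x)$ be the collection of blocks of all pieces with $x\in J_\alpha$ and $|J_\alpha|\ge L_{N_1}$. Define
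$$Y(x)^2=\sum_{\omega\in\mathcal B(x)}\mathbb E_{n\sim N_*}|v_\omega(x+P(n))|^2.$$
By periodicity and (5.3),
$$\|Y\|_{L^2(I_0)}^2\lesssim k^4.\tag{5.4}$$

Fix $\alpha$ and $\theta$. The frequencies of $\Lambda_\alpha$ resonant with $\theta$ at $N_1$ are pairwise adjacent, so they lie in one cell $\mathcal K_\alpha(\theta)$. If there are none, set $\mathcal K_\alpha(\theta)=\emptyset$. For $\xi\in\mathcal K_\alpha(\theta)$ we have
$$\xi+\kappa\theta=r_\xi+\beta_\xi,\qquad r_\xi\in\mathcal R(B'),\quad|\beta_\xi|\lesssim kBN_1^{-d},\tag{5.5}$$
where $B'=B^{Ck}$. The difference $\beta_\xi-b(\xi)$ is constant on the cell, so the list is ordered by $\beta_\xi$.

Put $\Phi_B=\Phi\,1_{[-B,B]^2}$. For $N\ge N_1$ define
$$v_\alpha^{N,\theta}=\sum_{\xi\in\mathcal K_\alpha(\theta)}\Phi_B(\beta_\xi N^d,\beta'N^\ell)\,c_{\alpha,\xi}\,e(\xi\,\cdot).$$
Then
$$A_Nv_\alpha(x,\theta)=A_*v_\alpha^{N,\theta}(x,\theta)+O(\lambda^3).\tag{5.6}$$

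To see this, compare the two sides frequency by frequency. For frequencies resonant at $N$, use (5.2). For the others, (5.1) applies on the left. On the right, such a frequency can appear only if $r_\xi\notin\mathcal R(B)$. It is then not resonant at $N_*$, and (5.1) applies again.

**Lemma 6.** Let $N'\ge N_1$, and let $a_\xi$, $\xi\in\mathcal K_\alpha(\theta)$, be complex numbers. Put $Z^2=\sum_\omega|\sum_{\xi\in\omega}a_\xi|^2$, where $\omega$ runs over the blocks of this cell on which $|\beta_\xi|\le BN'^{-d}$. Then the sequence
$$y_N=\sum_\xi a_\xi\,\Phi_B(\beta_\xi N^d,\beta'N^\ell)\qquad(N\in\mathcal S,\ N\ge N')$$
satisfies $\|y\|_V\lesssim k^2Z$.

**Proof.** For disjoint intervals $W_i\subset[-BN'^{-d},BN'^{-d}]$, decomposition into blocks gives
$$\sum_i\Big|\sum_{\beta_\xi\in W_i}a_\xi\Big|^2\lesssim kZ^2.\tag{5.7}$$
Let $\Psi$ belong to the Sobolev space $H^1(\mathbb R)$. Partial summation on each unit interval, followed by Cauchy–Schwarz and (5.7), gives
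$$\Big|\sum_{|\beta_\xi|N^d\le B}a_\xi\Psi(\beta_\xi N^d)\Big|\lesssim k^{1/2}Z\|\Psi\|_{H^1}.$$

By Plancherel's theorem, $\|\Phi(\cdot,s')\|_{H^1}\lesssim1$ and $\|\Phi(\cdot,s')-\Phi(\cdot,0)\|_{H^1}\lesssim|s'|$. The first bound handles the $O(k)$ scales with $1<|\beta'|N^\ell\le B$. At the scales with $|\beta'|N^\ell\le1$, the second bound lets us replace $\beta'$ by $0$, with errors that sum geometrically.

Finally, $|\partial_s\Phi(s,0)|\lesssim(1+|s|)^{-1}$. So $\Phi_B(\cdot,0)$ is a superposition, of total mass $O(k)$, of indicators of intervals $W\subset[-B,B]$. Each endpoint of $N^{-d}W$ moves monotonically with $N$. By (5.7), the sequence $\sum_{\beta_\xi\in N^{-d}W}a_\xi$ has $V$-norm $O(k^{1/2}Z)$. ∎

## 6. The approximation error is small at all scales and frequencies

**Proposition 7.** There is $c>0$ such that the following holds for all large $k$. For $x$ outside a set of density $\exp(-k^c)$, the conclusions of Lemma 4 hold and
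$$|A_N(f-w^k_{x,N})(x,\theta)|\le\exp(-k^c)$$
for all $\theta$ and all admissible $N\in\mathcal S$.

**Proof.** It suffices to prove such a bound for $w=w^{k+1}_{x,N}-w^k_{x,N}$. Indeed, we can then sum the bounds and the exceptional sets over all levels $k'\ge k$, decreasing $c$. By Lemma 4(1), $w^{k'}_{x,N}\to f$ on the finite set $I(x,N)$.

Pool the pieces of levels $k$ and $k+1$, with the appropriate signs, and discard their exceptional sets. Then $w$ is a sum of $O(k)$ pieces, and
$$\|w\|_{\mathcal F(I(x,N))}\le6\lambda.\tag{6.1}$$
Take $\delta=\exp(-k^{c_1})$, with $c_1<1/2$ so small that $K=K(\delta)\le\exp(k^{1/2})$. Then $K\lambda^{c'}\le\delta$ for any fixed $c'>0$ and large $k$.

Choose arbitrarily a frequency $\theta=\theta(x)$ and an admissible scale $N=N(x)$ for each remaining $x$ that has one. By Chebyshev's inequality, it is enough to show
$$\sum_x|A_Nw(x,\theta)|^2\lesssim k^C\delta^2|I_0|.\tag{6.2}$$
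We divide the points $x$ into cases.

**Case 1: $N<N_1$.** There are $O(k^3)$ such scales. For each of them and each grid interval $I$, apply Proposition 3 with $J=I$ to the points with $N(x)=N$ and $I(x,N)=I$. By (3.2) and (6.1),
$$|A_Nw(x,\theta)|^2\lesssim K^2\lambda^2+k\sum_{J_\alpha\supset I}|U(1-\Pi_\Xi)v_\alpha(x)|^2.$$
Summing and using (4.1) gives (6.2).

From now on $N\ge N_1$. If $D\neq0$ and $\theta$ is not within $BN^{-\ell}$ of $\mathcal R(B)$, then $A_Nw(x,\theta)=O(k\lambda^3)$ by (5.1). Otherwise put $s'=\beta'N^\ell$, so that $|s'|\le B$.

**Case 2: $|s'|\le\lambda^{-1/2}$.** Let $w^\sharp$ be the sum of the $v_\alpha^{N,\theta}$ over the pieces of $w$. By (5.6), it suffices to bound $A_*w^\sharp(x,\theta)$. Cut $\mathbb Z$ into intervals of length $L_{N_*}$. Apply Proposition 3 at scale $N_*$ to the points of each interval, taking $J$ to be its triple.

Lemma 6, with $N'=N$ and $a_\xi=c_{\alpha,\xi}\,U(1-\Pi_\Xi)[e(\xi\,\cdot)](x)$, gives
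$$|U(1-\Pi_\Xi)w^\sharp(x)|^2\lesssim k^C\sum_{\omega\in\mathcal B(x)}|U(1-\Pi_\Xi)v_\omega(x)|^2.$$
By Proposition 3, periodicity and (5.3), this sums over $x$ to $O(k^C\delta^2|I_0|)$.

By (3.1), the remaining part $U\Pi_\Xi w^\sharp(x)$ is a sum of at most $K$ terms
$$\sigma_*(\xi',\theta)\ \mathbb E_{m\in J-x}\,w^\sharp(x+m)e(-\xi'm).\tag{6.3}$$
It suffices to show that each is $O(\lambda^{1/2})$. For $m\in J-x$, (5.5) gives
$$w^\sharp(x+m)=\sum_{r\in\mathcal R(B')}z_r\,e((r-\kappa\theta)m)+O(\lambda),$$
where
$$z_r=\sum_\alpha\ \sum_{\xi\in\mathcal K_\alpha(\theta),\ r_\xi=r}c_{\alpha,\xi}\,e(\xi x)\,\Phi_B(\beta_\xi N^d,s')$$
and $\alpha$ runs over the pieces of $w$. Note that $\sum_r|z_r|\lesssim k\lambda^{-37}$.

At most one $r$ satisfies $\|r-\kappa\theta-\xi'\|_{\mathbb T}\le N_*^{-1/2}$. By summing geometric series, all the others together contribute $O(\lambda)$ to (6.3). If this $r$ is not in $\mathcal R(B)$, then $(\xi',\theta)$ is not resonant at $N_*$, and (6.3) is $O(\lambda)$.

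If $r\in\mathcal R(B)$, we claim that
$$z_r=N^{-d}\sum_m\phi_{s'}(m/N^d)\,e((\kappa\theta-r)m)\,w(x+m)+O(\lambda).\tag{6.4}$$
Expand $w$ into frequencies. A frequency with $\|\xi+\kappa\theta-r\|_{\mathbb T}\le BN^{-d}$ is resonant, so it lies in $\mathcal K_\alpha(\theta)$ and has $r_\xi=r$. Its Riemann sum equals $\Phi(\beta_\xi N^d,s')+O(BN^{-d})$. For any other frequency, partial summation bounds the sum by $O(\lambda^{-1/2}/B)$. This proves (6.4).

By admissibility, (6.4) involves $w$ only on $I(x,N)$. Partial summation and (6.1) now give $|z_r|\lesssim(1+|s'|)\lambda\lesssim\lambda^{1/2}$.

**Case 3: $\lambda^{-1/2}<|s'|\le B$.** Here $D\ne0$. Using (5.1) with $\lambda^{-1/2}$ in place of $B$, we get $\sup_\xi|\sigma_N(\xi,\theta)|\lesssim\lambda^{c/2}$. Form the operators $U$ as in Case 1, using only the points of Case 3. By (3.2), they have norm at most $2\delta$.

Put $\ell'=d$ if $\kappa=0$, and $\ell'=\ell$ otherwise. Call $\xi$ *active at $N$* if
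$$B^{-1}\le N^{\ell'}\operatorname{dist}(\xi,\mathcal R(B^2))\le B^2.$$
Each frequency is active at $O(k)$ scales. So, if $v_{\alpha,N}$ denotes the active part of $v_\alpha$, then
$$\sum_N\|v_{\alpha,N}\|^2_{\ell^2(J_\alpha)}\lesssim k\|v_\alpha\|^2_{\ell^2(J_\alpha)}.$$
Summing as in Case 1, the active parts satisfy (6.2).

If $\kappa\ne0$, every resonant frequency is active. Indeed, $\xi=r-\kappa r'+\beta-\kappa\beta'$ and $|\beta|N^\ell\le B/N$. The inactive part of a piece therefore contributes $O(\lambda^3)$.

If $\kappa=0$, the inactive resonant frequencies are those with $|\beta|N^d<1/B$. As in the proof of (5.6), the inactive part of $v_\alpha$ contributes
$$\Phi(0,s')\sum_{\xi\in\mathcal K_\alpha(\theta),\ |\beta_\xi|N^d<1/B}c_{\alpha,\xi}\,e(\xi x)\,\sigma_*(\xi,\theta)+O(\lambda^3).$$
The sum runs over a union of $O(k)$ blocks, so it is $O(kY(x))$. Integration by parts gives $|\Phi(0,s')|\lesssim\lambda^{1/2}$. Now (5.4) gives (6.2). ∎

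## 7. Small variation away from a few frequencies

We use the Halász–Montgomery large values argument.

**Lemma 8.** Let $a_n$ be vectors in a Hilbert space with $\mathbb E_{n\sim N}\|a_n\|^2\le Y^2$, and put $z(\theta)=\mathbb E_{n\sim N}\,a_ne(\theta Q(n))$. For $0<\tau<1/2$ there is a set of at most $\tau^{-C}$ points such that every $\theta$ with $\|z(\theta)\|>\tau Y$ is within $\tau N^{-d'}$ of one of them, say $\theta_0$. Moreover $\|z(\theta)-z(\theta_0)\|\lesssim\tau Y$.

**Proof.** Suppose that $\theta_1,\dots,\theta_m$ satisfy $\|z(\theta_i)\|>\tau Y$, and that $|\mathbb E_{n\sim N}e((\theta_i-\theta_j)Q(n))|\le\tau^2/2$ for $i\ne j$. The Gram matrix of the functions $e(\theta_iQ)$ has norm at most $1+m\tau^2/2$. Thus $m\tau^2\le1+m\tau^2/2$, so $m\le2\tau^{-2}$.

Take a maximal such family and apply (W) to $(\theta-\theta_i)Q$. This gives the required set. The last assertion follows from $|Q(n)|\lesssim N^{d'}$. ∎

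**Proposition 9.** There is $C_1\ge1$ such that the following holds for every fixed $C_2\ge1$ and all sufficiently small $\epsilon$. There is $B\ge2$ with $\log B\le\log^{O(1)}(1/\epsilon)$, and for each $x$ outside a set of density $\epsilon$ there is $\Theta\subset\mathbb T$ with $|\Theta|\le\epsilon^{-C_1}$, such that for every $\theta$ the sequence
$$A_Nf(x,\theta)\,1_{\{\operatorname{dist}(\theta,\Theta)>BN^{-d'}\}}\qquad(N\in\mathcal S\text{ admissible})\tag{7.1}$$
is uniformly within $\epsilon^{C_2}$ of a sequence of $V$-norm at most $\epsilon$.

**Proof.** Take the least $k$ with $\exp(-k^c)\le\epsilon^{C_2}/4$, where $c$ is from Proposition 7. Then $k\le\log^{O(1)}(1/\epsilon)$. Use the pieces of level $k$ and the notation of Section 5. Discard the exceptional set of Proposition 7 and the set $\{Y>1/\epsilon\}$. By (5.4), their total density is at most $\epsilon$. Fix a remaining $x$ and put $\tau=\epsilon^3$.

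For each of the $O(k^3)$ scales $N<N_1$, apply Lemma 8 to $A_Nf(x,\cdot)$ and put the resulting points into $\Theta$. The corresponding terms of (7.1) are then at most $\tau$ in modulus.

For $N\ge N_1$, Proposition 7 and (5.6) show that $A_Nf(x,\theta)$ is within $\epsilon^{C_2}$ of
$$y_N(\theta)=\sum_{\alpha\in\mathcal A(x,N)}A_*v_\alpha^{N,\theta}(x,\theta).$$

*Choice of the remaining points.* Put $z_\omega(\theta)=A_*v_\omega(x,\theta)$. Apply Lemma 8 at scale $N_*$ to the vector $z=(z_\omega)_{\omega\in\mathcal B(x)}$, with $Y=Y(x)$. Call the resulting set $\Theta^0$.

For each block fix $\xi_\omega\in\omega$, and let
$$\Theta_\omega=\{\theta:\xi_\omega+\kappa\theta\in\mathcal R(B')\}\ \text{ if }\kappa\neq0,\qquad\Theta_\omega=\mathcal R(B)\ \text{ if }\kappa=0.$$
For $\theta_0\in\Theta^0$, the arc of radius $N_*^{-1/2}$ about $\theta_0$ contains at most one point of each $\Theta_\omega$. Place mass $|z_\omega(\theta_0)|^2$ at that point. Summing over $\omega$ gives a measure $\nu_{\theta_0}$ of mass at most $Y^2$.

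Choose $O(\tau^{-2})$ points of the arc so that every subarc avoiding them has mass at most $\tau^2Y^2$, and put them into $\Theta$. In total $|\Theta|\lesssim k^3\tau^{-C}+\tau^{-C-2}$. For small $\epsilon$ this is at most $\epsilon^{-C_1}$, with $C_1$ independent of $C_2$.

*The variation bound.* Fix $\theta$, and let $N'\ge N_1$ be the least scale with $\operatorname{dist}(\theta,\Theta)>BN'^{-d'}$. If there is no such scale, we are done. If $D\ne0$ and $\theta$ is not within $BN'^{-\ell}$ of $\mathcal R(B)$, then $y_N(\theta)=0$ for $N\ge N'$, and we are again done.

Otherwise, note that the pieces in one class of Lemma 4(2) are used on disjoint runs of scales. Their $V$-norms therefore add in squares, up to a constant. Lemma 6 gives
$$\|(y_N(\theta))_{N\ge N'}\|_V\lesssim k^C\Big(\sum_{\omega\in\mathcal B'}|z_\omega(\theta)|^2\Big)^{1/2},\tag{7.2}$$
where $\mathcal B'\subset\mathcal B(x)$ consists of the blocks of the cells $\mathcal K_\alpha(\theta)$ on which $|\beta_\xi|\le BN'^{-d}$.

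Every $\omega\in\mathcal B'$ satisfies $\operatorname{dist}(\theta,\Theta_\omega)\le BN'^{-d'}$. For $\kappa\neq0$ this follows from (5.5) and $d'=d$. For $\kappa=0$ it follows from $d'=\ell$.

We claim that the square root in (7.2) is $O(\tau Y)$. This is clear if $\|z(\theta)\|\le\tau Y$. Otherwise we may replace $z(\theta)$ by $z(\theta_0)$ for a nearby $\theta_0\in\Theta^0$, at cost $O(\tau Y)$. The resulting sum is at most the $\nu_{\theta_0}$-mass of the arc of radius $BN'^{-d'}$ about $\theta$. That arc avoids $\Theta$, so its mass is at most $\tau^2Y^2$.

The total $V$-norm is thus $O(k^C\tau(1+Y))=O(k^C\epsilon^2)$, which is at most $\epsilon$. ∎

## 8. The maximal estimate

**Proposition 10.** For every $\epsilon>0$ there are $\lambda>0$ and $A<\infty$ with the following property. Let $f:\mathbb Z\to\mathbb C$ be 1-bounded, and let $\mathcal S\subset\{\lfloor\rho^j\rfloor\}$ be finite. For all $x\in\mathbb Z$ outside a set of upper density at most $\epsilon$, the multipliers $m_N=A_Nf(x,\cdot)$ satisfy:

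**(a)** $\|m_N\|_\infty\le\epsilon$ for each $N\in\mathcal S$ such that $\|f\|_{\mathcal F(J)}\le\lambda$ for all intervals $J\ni x$ with $|J|\ge N$;

**(b)** $\|(m_N)_{N\in\mathcal S}\|_*\le\epsilon+A\max_{N\in\mathcal S}\|m_N\|_\infty$.

**Proof.** It suffices to treat one grid, one interval $I_0$, and the admissible scales, with $\epsilon/4$ in place of $\epsilon$. Part (a) follows from Proposition 7 and Lemma 4(3).

For (b), apply Proposition 9 with $C_2=C_1+2$ and $\epsilon_j=2^{-j}$ for all $j\ge j_0$. The exceptional sets have total density at most $2^{1-j_0}$. Fix $x$ outside them.

Enlarging $\Theta$ or $B$ only truncates the sequences (7.1) further. So we may assume that the sets $\Theta_j$ are nonempty and increasing, and that $B_j\uparrow\infty$, at the cost of constant factors in the bounds. Put
$$\Omega_N^j=\{\theta:\operatorname{dist}(\theta,\Theta_j)\le B_jN^{-d'}\},\qquad m_N^j=m_N1_{\mathbb T\setminus\Omega_N^j}.$$
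Then $|m_N^j|\lesssim\epsilon_j$, and we have the finite decomposition
$$m_N=m_N1_{\Omega_N^{j_0}}+\sum_{j\ge j_0}m_N^j1_{\Omega_N^{j+1}}.\tag{8.1}$$
We claim that
$$\big\|(m_N^j1_{\Omega_N^{j+1}})_N\big\|_*\lesssim j^C\epsilon_j.\tag{8.2}$$

*Freezing the frequency.* Let $\theta^*$ be a nearest point of $\Theta_{j+1}$ to $\theta$. Let $\Omega_N'$ be the neighborhood of $\Theta_{j+1}$ whose radius is the largest power of two not exceeding $\epsilon_jN^{-d'}$. For every $\theta$,
$$\sum_N\big|m_N^j(\theta)1_{\Omega_N^{j+1}}(\theta)-m_N^j(\theta^*)1_{\Omega'_N}(\theta)\big|^2\lesssim j^C\epsilon_j^2.\tag{8.3}$$

Indeed, $\theta\in\Omega_N^{j+1}\setminus\Omega_N'$ for only $O(j^C)$ scales. If $\theta\in\Omega_N'$ and exactly one of $\theta,\theta^*$ lies in $\Omega_N^j$, then $N^{d'}\operatorname{dist}(\theta,\Theta_j)\in[B_j-1,B_j+1]$, which allows $O(1)$ scales. At the other scales with $\theta\in\Omega_N'$, the difference is $O(N^{d'}|\theta-\theta^*|)$, and these terms sum geometrically to $O(\epsilon_j)$.

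By (8.3) and Plancherel's theorem, it remains to treat the multipliers $m_N^j(\theta^*)1_{\Omega_N'}(\theta)$.

*Reducing the number of jumps.* For each $\theta^*\in\Theta_{j+1}$, take the approximating sequence from Proposition 9, and hold its value fixed until it has moved by $\epsilon_j^{C_2}$. This gives
$$m_N^j(\theta^*)=s_N(\theta^*)+O(\epsilon_j^{C_2}),$$
where $s_N(\theta^*)$ has $V$-norm $O(\epsilon_j)$ and $O(\epsilon_j^{-2C_2})$ jumps. Treating each $\theta^*$ separately and using (B), the errors contribute $O(\epsilon_j^{C_2}|\Theta_{j+1}|j^2)=O(\epsilon_j)$ to (8.2).

*The Rademacher–Menshov argument.* As $N$ varies, the multiplier $\theta\mapsto s_N(\theta^*)$ takes $\epsilon_j^{-O(1)}$ successive values $s^{(0)},s^{(1)},\dots$. Each is $s^{(0)}$ plus $O(j)$ increments $s^{(b)}-s^{(a)}$ over dyadic intervals $[a,b)$. The variation bound gives, pointwise on $\mathbb T$,
$$|s^{(0)}|^2+\sum_{[a,b)}|s^{(b)}-s^{(a)}|^2\lesssim j\epsilon_j^2.$$
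Apply Cauchy–Schwarz, then (B) to each increment, then Plancherel's theorem. This gives $\|(s_N1_{\Omega'_N})\|_*\lesssim j^3\epsilon_j$ and proves (8.2).

Choose $j_0$ so large that the sum of (8.2) over $j\ge j_0$ and the exceptional density are both at most $\epsilon/4$.

It remains to bound the first term of (8.1). Let $W=\max_N\|m_N\|_\infty$. Bernstein's inequality gives $\|m_N'\|_\infty\lesssim N^{d'}W$. Define $\theta^*$ and $\Omega_N'$ as above, now using $\Theta_{j_0}$ and $\epsilon_{j_0}$. As in (8.3), replacing $m_N1_{\Omega_N^{j_0}}$ by $m_N(\theta^*)1_{\Omega'_N}$ costs $O_{j_0}(W)$. By (B), applied to each $\theta^*$ separately, the latter family has $*$-norm $O_{j_0}(W)$. ∎

## 9. Proofs of Theorems 1 and 2

There are countably many pairs $P,Q$, so we fix one.

**Bounded functions orthogonal to the eigenfunctions.** Let $T$ be ergodic, and let $f$ be orthogonal to all eigenfunctions, with $|f|\le1$. Put $f_x(m)=f(T^mx)$ and $m_N^x=A_Nf_x(0,\cdot)$. Bourgain's uniform Wiener–Wintner theorem [B3], applied to $T$ and $T^{-1}$, states that
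$$\sup_\xi\Big|\frac1L\sum_{m\le L}f(T^{\pm m}x)e(\xi m)\Big|\to0\quad\text{for a.e. }x.$$
Consequently $\sup\{\|f_x\|_{\mathcal F(J)}:0\in J,\ |J|\ge N\}\to0$ almost everywhere as $N\to\infty$.

For fixed $\epsilon$ and $\mathcal S$, consider the measurable set of $x$ for which a conclusion of Proposition 10 fails for $f_x$ at the point $0$. Every orbit visits this set with upper density at most $\epsilon$. By Birkhoff's theorem, its measure is at most $\epsilon$.

Let $\mathcal S$ increase to a sufficiently late tail of $\{\lfloor\rho^j\rfloor\}$. Since $\epsilon$ is arbitrary, (a) gives $\|m_N^x\|_\infty\to0$ almost everywhere along this sequence. Then (b) gives
$$\lim_{N_0\to\infty}\big\|(m_N^x)_{N=\lfloor\rho^j\rfloor\ge N_0}\big\|_*=0\quad\text{for a.e. }x.\tag{9.1}$$

Fix $x$ for which these statements hold for all $\rho=1+1/i$, $i\ge1$. This choice does not involve a second system. For any $(Y,\nu,S)$ and any bounded $g$, Calderón's transference principle bounds
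$$\Big\|\sup_{N=\lfloor\rho^j\rfloor\ge N_0}\big|\mathbb E_{n\sim N}f(T^{P(n)}x)g(S^{Q(n)}y)\big|\Big\|_{L^2(Y)}$$
by $\|g\|_2$ times the norm in (9.1). So these averages tend to zero for almost every $y$ along each of the lacunary sequences.

Letting $\rho\to1$ gives convergence along all $N$. Repeated halving of $[1,N]$ then shows that (1.1) tends to zero for almost every $y$. The same two steps show that (1.2) tends to zero uniformly in $\theta$.

**Eigenfunctions.** If $Tf=e(\xi)f$, then (1.1) equals
$$f(x)\,\frac1N\sum_{n\le N}e(\xi P(n))g(S^{Q(n)}y).$$
For commuting transformations $T_1,T_2$ and $F\in L^2$, the averages of $F\circ T_1^{P(n)}T_2^{Q(n)}$ converge almost everywhere [B1, Theorem 6], [MT]. Applying this on $\mathbb T\times Y$ gives convergence for almost every $y$.

If $1,P,Q$ are linearly independent, then $D\neq0$. For fixed $B$, resonance at $N$ then forces $\xi$ to be within $O(B/N)$ of $\mathcal R(B^2)$. By (5.1), $\sup_\theta|\sigma_N(\xi,\theta)|\to0$ for irrational $\xi$.

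**Approximation.** Let $M_Ph=\sup_N\frac1N\sum_{n\le N}|h|\circ T^{P(n)}$, and define $M_Q$ on $Y$ in the same way. These operators are bounded on every $L^s$ with $s>1$ [B2].

We may assume that $p$ and $q$ are finite. Since $1/p+1/q<1$, there are rational conjugate exponents $r<p$ and $r'<q$. By Hölder's inequality, (1.1) is bounded by
$$(M_P|f|^r(x))^{1/r}\,(M_Q|g|^{r'}(y))^{1/r'}.\tag{9.2}$$
If $f_i\to f$ fast enough in $L^p$, then $M_P|f-f_i|^r\to0$ almost everywhere, for all rational $r\in[1,p)$. This null set does not depend on $Y$.

Hence the conclusion of Theorem 1 is preserved under $L^p$ limits in $f$, and it extends from bounded $g$ to $g\in L^q$. Uniform convergence of (1.2) to zero is also preserved under $L^p$ limits.

In an ergodic system, finite sums of eigenfunctions and bounded functions orthogonal to all eigenfunctions span a dense subspace of $L^p$. This proves Theorem 1 for ergodic $T$.

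Subtracting conditional expectations shows that no eigenfunctions are needed in this approximation under hypothesis (1) of Theorem 2, and only those with irrational $\xi$ are needed under hypothesis (2). This proves the uniform statements. The limits in Theorem 1 are then zero, by the spectral theorem for bounded $g$ and by (9.2) in general.

**Non-ergodic systems.** Let $\mathbb D$ be the closed unit disc. Call $a\in\mathbb D^{\mathbb Z}$ *bad* if, for some shift-invariant Borel probability measure on $\mathbb D^{\mathbb Z}$, the averages $\frac1N\sum_{n\le N}a_{P(n)}b_{Q(n)}$ diverge for a set of $b$ of positive measure.

The set of bad sequences is the projection of a Borel set, so it is universally measurable. We have shown that it is null for every ergodic invariant measure. By ergodic decomposition it is null for every invariant measure. This proves Theorem 1 for bounded functions on any system, and (9.2) extends it to the stated exponents.

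Finally, let $S$ be the rotation of $\mathbb T$ by $\theta$ and let $g(y)=e(y)$. Theorem 1 shows that (1.2) converges for every $x\in X_f$ and every $\theta$. ∎
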